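# Coverage and adaptation of posterior distributions based on log-concave priors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider posterior distributions under arbitrary log-concave priors, which may depend on the sample size and need not be product measures. Our main result bounds the spread of the posterior at one parameter from below, in terms of its rate of contraction at neighbouring parameters. It has two consequences. First, optimal contraction implies coverage. In linear Gaussian models, for any norm in which the minimax rate is given by Fano's method, a log-concave prior attaining this rate yields credible balls which are honest confidence sets after inflation by a constant. No self-similarity assumption is needed. The same holds in density estimation and classification under the usual prior mass condition. Second, no log-concave prior adapts to smoothness, and we find the exact price. For example, if the rate is to be parametric at the origin, then the best rate over $\beta$-smooth functions is $n^{-\beta/(2\beta+2)}$ for the posterior and $n^{-\beta/(2\beta+3/2)}$ for its mean, up to logarithmic factors which we also determine. Explicit Laplace priors attain these rates.

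## 1. Introduction

Gaussian process priors, Besov-space priors and total variation priors are all log-concave. When the log-likelihood is concave, they lead to convex optimization problems and to log-concave sampling problems. This is a main reason for their use in imaging and inverse problems. Agapiou, Dashti and Helin [3] extended the Gaussian contraction theory of van der Vaart and van Zanten [26] to the $p$-exponential members of this class. They showed that suitably tuned ones attain minimax rates over Besov classes, including spatially inhomogeneous ones.

Such a theory leaves two questions unanswered. Can the credible sets of these posteriors be trusted? Can the tuning to the unknown smoothness be avoided without giving up log-concavity? We answer both, for all log-concave priors, by means of a single inequality.

### 1.1. Contraction and credible sets

Let $X\sim P_\theta^{(n)}$ and let $\Pi_n(\cdot|X)$ be the posterior under a prior $\Pi_n$. It *contracts at rate $\epsilon_n$ uniformly over $\mathcal F$*, for a semimetric $d$, if for some constant $K$
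$$\sup_{\theta_0\in\mathcal F}E_{\theta_0}\Pi_n\big(\theta:d(\theta,\theta_0)>K\epsilon_n\,\big|\,X\big)\to0 .$$
Given a centre $\hat\theta=\hat\theta(X)$ and $\delta\in(0,1)$, let $\hat r$ be the smallest radius for which the closed ball around $\hat\theta$ has posterior mass at least $1-\delta$. We call credible balls *honest over $\mathcal F_0$* if for every $\delta$ there is a constant $L$ such that, for every choice of centre,
$$\inf_{\theta_0\in\mathcal F_0}P^{(n)}_{\theta_0}\big(d(\hat\theta,\theta_0)\le L\hat r\big)\to1 .$$

Contraction bounds the posterior spread from above, whereas coverage requires a bound from below. It has been known since Cox [12] and Freedman [14] that coverage can fail. For Gaussian priors in conjugate models it has been studied by explicit calculation [18, 24]. With data-driven hyperparameters it holds only after some truths are excluded [24]. Castillo and Nickl [10] and Ray [22] use Bernstein–von Mises theorems in weak norms, with credible sets built from those norms. Rousseau and Szabó [23] treat sieve priors in general models, under a polished tail condition and with a growing inflation factor. We know of no coverage theory comparable in scope to the contraction theory of [26, 3].

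### 1.2. Adaptation and lower bounds

Adaptation has been obtained by placing hyperpriors on $p$-exponential priors [4, 16] and by using heavier tails [1, 2]. Both devices sacrifice log-concavity. Existing lower bounds do not show that this is necessary, since they concern Gaussian priors [9, 5] or particular product priors [11, 2]. In particular, the method of Castillo [9] needs upper bounds on shifted small ball probabilities, which were left open for $p<2$ in [3, Remark 3.3].

### 1.3. Our contribution

In Section 2 we show that a log-concave measure which charges many separated balls cannot concentrate on any one small ball. In Section 3 we deduce our main result, Theorem 3.2. In the white noise model with $L_2$-loss it says, informally,
$$(\text{spread at }\theta_0)\times(\text{rate near }\theta_0)\ \gtrsim\ \frac{\text{local entropy at }\theta_0}{n}. \tag{1}$$
The theorem holds for any continuous seminorm and any bounded linear forward operator. It uses no small ball estimates.

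In Section 4 we obtain honest credible balls and bands in white noise, linear inverse problems and density estimation, and honest credible balls in classification. The results apply to the optimally tuned priors of [26, 3].

In Section 5 we determine the adaptive rates available to log-concave priors, for the posterior and for its mean. We also show that a mixture of $J$ log-concave priors is minimax for at most $J$ smoothness levels.

All proofs are in the supplementary material.

### 1.4. Notation

Throughout, $\Theta$ is a separable Banach space, $\|\cdot\|$ is a continuous seminorm on it, and $B(v,r)=\{\theta:\|\theta-v\|\le r\}$. The norm of $\ell_2$ is $|\cdot|$. As in [3], for $1\le q<\infty$ and $\beta>0\vee(1/q-1/2)$, the space $B^\beta_q\subset\ell_2$ has norm $(\sum_\ell \ell^{q(\beta+1/2)-1}|\theta_\ell|^q)^{1/q}$. Its unit ball is $\mathcal F^\beta_q$. The symbols $\lesssim,\gtrsim,\asymp$ hide constants independent of $n$. An event involving all balls is said to have high probability if it contains a measurable event of high probability.

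## 2. Log-concave measures and their properties

### 2.1. Convexity

**Definition 2.1.** A Borel probability measure $\nu$ on $\Theta$ is *log-concave* if $\nu(C)\ge\nu(A)^t\nu(B)^{1-t}$ for all $t\in(0,1)$ and all Borel sets with $tA+(1-t)B\subset C$.

Gaussian and $p$-exponential measures are log-concave; see [6] and [3, Proposition 2.3]. The property is preserved by continuous linear maps and by limits in total variation. Applying the definition to level sets, and then the one-dimensional Prékopa–Leindler inequality, gives
$$\int H\,d\nu\ge\Big(\int F\,d\nu\Big)^t\Big(\int G\,d\nu\Big)^{1-t} \tag{2}$$
for nonnegative Borel functions with $H(tx+(1-t)y)\ge F(x)^tG(y)^{1-t}$. In particular, a log-concave prior and a continuous concave log-likelihood give a log-concave posterior.

### 2.2. Spread

**Proposition 2.2.** *Let $\nu$ be log-concave. Suppose that $\|\theta_i-\theta_j\|\ge4\epsilon$ for $1\le i<j\le M$, and that $\nu(B(\theta_j,\epsilon))\ge e^{-P}$ for all $j$. Then*
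$$\sup_{v\in\Theta}\nu\big(B(v,t\epsilon)\big)\le e^{tP}/M,\qquad 0<t<1 .$$

Counting disjoint balls gives $M\le e^P$ for any measure. This is the argument of Kuelbs and Li [19] behind the entropy bounds in [26, 3]. We combine it with a shrinking step, as in Borell's lemma [6], which replaces $P$ by $tP$.

## 3. General spread theorem for log-concave priors

Let $A:\Theta\to\ell_2$ be bounded and linear, and suppose that we observe
$$X_\ell=(A\theta)_\ell+n^{-1/2}Z_\ell,\qquad \ell\in\mathbb N, \tag{3}$$
with independent standard normal $Z_\ell$. This covers the white noise model, Gaussian regression and linear inverse problems. The laws $P^{(n)}_\theta$ are equivalent, so "almost every $x$" is unambiguous.

**Proposition 3.1.** *Let $\Pi$ be log-concave and $h\in\Theta$. For almost every $x$ the posterior $\Pi(\cdot|x)$ is log-concave, and for all Borel sets $B$*
$$\Pi(B|x)\ge e^{-n|Ah|^2}\,\Pi(B|x+Ah)^2 .$$

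For general priors, a change of measure bounds the *expected* posterior mass near an alternative from below; see Hoffmann, Rousseau and Schmidt-Hieber [17]. That expectation may come entirely from rare data. Under log-concavity the bound holds for typical data, and this gives our main result.

**Theorem 3.2.** *Let $\Pi$ be a log-concave prior in model (3), and let $\theta_0\in\Theta$. Suppose that $\theta_1,\dots,\theta_M$ satisfy, for $i\ne j$ in $\{1,\dots,M\}$,*
$$\|\theta_i-\theta_j\|\ge4\epsilon,\qquad n|A(\theta_j-\theta_0)|^2\le\Delta,\qquad E_{\theta_j}\Pi\big(\|\theta-\theta_j\|>\epsilon\,\big|\,X\big)\le\eta .$$
*Then, with $P^{(n)}_{\theta_0}$-probability at least $1-4\eta$,*
$$\sup_{v\in\Theta}\Pi\big(B(v,t\epsilon)\,\big|\,X\big)\le 8e^{t\Delta}/M\qquad\text{for all }0<t<1 .$$

Fano's lemma says that the hypotheses are contradictory if $\Delta$ is a small multiple of $\log M$, and gives no information for larger $\Delta$. In that range Theorem 3.2 bounds the spread from below by a multiple of $\epsilon\log M/\Delta$. When $\Delta\asymp n\epsilon^2$ this is (1).

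**Definition 3.3.** The posterior has *exact order $\epsilon_n$ on $\mathcal F_0$* if it contracts at rate $\epsilon_n$ uniformly over $\mathcal F_0$, and for every $\delta\in(0,1)$ there is $c>0$ with
$$\inf_{\theta_0\in\mathcal F_0}P^{(n)}_{\theta_0}\big(\text{every ball of radius }c\epsilon_n\text{ has posterior mass}<1-\delta\big)\to1 .$$

**Lemma 3.4.** *In any model, suppose that the posterior has exact order $\epsilon_n$ on $\mathcal F_0$. Then credible balls are honest over $\mathcal F_0$, and the posterior contracts at a rate $o(\epsilon_n)$ at no point of $\mathcal F_0$. If the centre minimizes $\hat r$ up to a factor two, then $\hat r\asymp\epsilon_n$ with probability tending to one, uniformly over $\mathcal F_0$.*

The next definition describes the configurations used in standard proofs of minimax lower bounds [25, Chapter 2]. It does not involve the prior.

**Definition 3.5.** Let $\mathcal F_0\subset\mathcal F$. We call $\epsilon_n$ a *Fano rate* for $(\mathcal F,\mathcal F_0)$ if for every $\kappa\ge2$ there is $C_\kappa\ge1$ with the following property. For all large $n$ and all $\theta_0\in\mathcal F_0$, there are $M\ge\kappa$ points $\theta_j\in\mathcal F$ at mutual distance at least $\kappa\epsilon_n$, with $n|A(\theta_j-\theta_0)|^2\le C_\kappa\log M$.

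**Corollary 3.6.** *Let $\Pi_n$ be log-concave priors in model (3), and let $\epsilon_n$ be a Fano rate for $(\mathcal F,\mathcal F_0)$. If the posterior contracts at rate $\epsilon_n$ uniformly over $\mathcal F$, then it has exact order $\epsilon_n$ on $\mathcal F_0$. In particular, credible balls are honest over $\mathcal F_0$.*

**Remark 3.7.** The factor $L$ depends on the classes and on the contraction constant $K$. It cannot be dropped even for Gaussian priors [18].

Log-concavity cannot be dropped either. In the white noise model, mix an optimally tuned Gaussian prior with the point mass at zero, with equal weights. The rate is unchanged. However, the posterior mass of $\{0\}$ tends to one under $\theta_0=0$, and by contiguity also under $\theta_0=(n^{-1/2},0,\dots)$. No inflation of the credible ball $\{0\}$ covers this truth.

## 4. Coverage for specific models

Fix a smooth function $\phi$ supported in $(0,1)$, with $|\phi|\le1$, $\phi=1$ on $[\frac18,\frac38]$ and $\phi=-1$ on $[\frac58,\frac78]$. Put $\phi_{D,i}(x)=\phi(Dx-i+1)$ for $1\le i\le D$. We call a bounded set $\mathcal F\subset C[0,1]$ *$\beta$-thick around $\mathcal F_0$* if there is $a_0>0$ such that
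$$w_0+\sum_{i=1}^Da_i\phi_{D,i}\in\mathcal F\qquad\text{whenever } w_0\in\mathcal F_0,\ D\in\mathbb N,\ \max_i|a_i|\le a_0D^{-\beta}.$$
For example, a $\beta$-Hölder ball is $\beta$-thick around any smaller concentric ball.

### 4.1. White noise model and linear inverse problems

**Theorem 4.1.** *In each of the following cases $\epsilon_n$ is a Fano rate. Hence every sequence of log-concave priors with contraction rate $\epsilon_n$ uniformly over $\mathcal F$ has honest credible balls over $\mathcal F_0$.*

*i) $\Theta=\ell_2$ with its own norm, and $|A\theta|^2\lesssim\sum_\ell\ell^{-2s}\theta_\ell^2$ for some $s\ge0$. The classes $\mathcal F_0\subsetneq\mathcal F$ are centred balls of $B^\beta_q$, and $\epsilon_n=n^{-\beta/(2\beta+2s+1)}$.*

*ii) $\Theta=C[0,1]$, $A$ is the embedding into $L_2[0,1]\cong\ell_2$, and $\mathcal F$ is $\beta$-thick around $\mathcal F_0$. The loss is the supremum norm, and $\epsilon_n=(\log n/n)^{\beta/(2\beta+1)}$.*

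*iii) $\Theta=\ell_2$ with its own norm, $A$ is the identity, $\mathcal F$ is any compact symmetric convex set, and $\mathcal F_0=\mathcal F/2$. Here*
$$\epsilon_n=\sup\{\epsilon:n\epsilon^2\le\log M_{\rm loc}(\epsilon)\},$$
*where $M_{\rm loc}(\epsilon)$ is the largest size of an $(\epsilon/c_*)$-separated subset of $\mathcal F\cap B(\theta,\epsilon)$ over $\theta\in\mathcal F$, for a fixed large $c_*$. We assume that $n\epsilon_n^2\to\infty$, and that $\epsilon_{n/T}\ge2\epsilon_n$ for some $T>1$ and all large real $n$.*

The equation in (iii) is the one which characterizes minimax rates over convex sets; see Neykov [21].

Part (i) applies to the $\beta$-regular $p$-exponential priors of [3, Theorem 5.5] for $q\ge2$. It also applies to the rescaled priors with $p=q<2$ of [3, Theorem 5.9]. In particular, for $\beta>1$, rescaled Laplace priors give honest credible balls of minimax size over the spatially inhomogeneous balls of $B^\beta_1$.

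### 4.2. Density estimation and classification

Let $\Theta=C[0,1]$. We consider $n$ independent observations from one of two models.

- *Density estimation.* The observations have density $f_w=e^w/\int e^w$ on $[0,1]$, and $d$ is the Hellinger distance $\|\sqrt f-\sqrt g\|_{L_2}$.
- *Classification.* We observe $(U_i,Y_i)$, with $U_i$ uniform on $[0,1]$ and $P(Y_i=1|U_i)=f_w(U_i)$, where $f_w=(1+e^{-w})^{-1}$. Here $d$ is the $L_2$-distance.

Credible balls are formed for $f_w$.

**Theorem 4.2.** *Let $\mathcal F$ be $\beta$-thick around $\mathcal F_0$, and let $\epsilon_n\to0$ with $n\epsilon_n^2\to\infty$. Suppose that $\Pi_n$ is log-concave and that, for large $n$,*
$$\Pi_n\big(\|w-w_1\|_\infty\le\epsilon_n\big)\ge e^{-n\epsilon_n^2}\qquad\text{for all }w_1\in\mathcal F. \tag{4}$$
*Then in both models the posterior contracts in $d$ at rate $\epsilon_n$ uniformly over $\mathcal F_0$. Moreover, for some $c>0$,*
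$$\sup_{g}\Pi_n\Big(\|f_w-g\|_{L_1}\le \frac{c}{n\,\epsilon_n^{1+1/\beta}}\,\Big|\,X\Big)\to0 \tag{5}$$
*in probability, uniformly over $\mathcal F_0$. If $\epsilon_n\asymp n^{-\beta/(2\beta+1)}$, then the posterior has exact order $\epsilon_n$ on $\mathcal F_0$, and credible balls are honest, both for $d$ and for the $L_1$-distance.*

Condition (4) is what the concentration function provides in [26, 3], and no entropy condition is needed. By [3, Theorem 2.13 and Proposition 6.5], it holds over $\alpha$-Hölder balls for the $\alpha$-regular $p$-exponential priors, $1\le p\le2$, with $\epsilon_n\asymp n^{-\alpha/(2\alpha+1)}$. These priors, including the Gaussian one, therefore have honest credible balls over every Hölder ball of smoothness at least $\alpha$.

For bands, contraction alone is again sufficient.

**Theorem 4.3.** *In density estimation, let $\Pi_n$ be log-concave, let $\mathcal F$ be $\beta$-thick around $\mathcal F_0$, and let $\epsilon_n=(\log n/n)^{\beta/(2\beta+1)}$. Suppose that the posterior of $f_w$ contracts in supremum norm at rate $\epsilon_n$, uniformly over $\mathcal F$. Then it has exact order $\epsilon_n$ on $\mathcal F_0$ in this norm, and credible bands are honest over $\mathcal F_0$.*

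## 5. Adaptation in the separable Hilbert space setting

Let $\Theta=\ell_2$ and let $A$ be the identity. By Theorem 4.1 and Lemma 3.4, a log-concave prior which is minimax over a ball of $B^\beta_q$ cannot contract faster at any interior point. Thus no log-concave prior is minimax for two smoothness levels. We now determine how much is lost.

### 5.1. Log-concave priors

Let $m(X)$ be the coordinatewise posterior mean. The risks of the posterior and of its mean are
$$R_1(\theta)=E_\theta\int|\theta'-\theta|^2\,\Pi_n(d\theta'|X),\qquad R_2(\theta)=E_\theta|m(X)-\theta|^2\le R_1(\theta).$$
In the spirit of the constrained risk inequality of Brown and Low [8], we prescribe a rate $r_n=n^{-\rho}$, $0<\rho\le\frac12$, at a single point. For $k\in\{1,2\}$ put
$$e_k(\beta)=\frac{\beta}{2k\beta+k+1},\qquad \psi_{n,k}(\beta)=\Big(\frac{\log n}{n^{k+1}r_n^2}\Big)^{e_k(\beta)} .$$

**Theorem 5.1.** *Let $k\in\{1,2\}$, and let $\Pi_n$ be log-concave priors with $R_k(\theta_0)\lesssim r_n^2$ at some $\theta_0$. Consider $\beta$ such that $\beta/(2\beta+1)<\rho$ and $\theta_0\in\frac12\mathcal F^\beta_q$.*

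*i) For each such $\beta$, we have $\sup_{\mathcal F^\beta_q}R_k\gtrsim(n^{k+1}r_n^2)^{-2e_k(\beta)}$.*

*ii) There is no nondegenerate interval of such $\beta$ at every point of which $\sup_{\mathcal F^\beta_q}R_k=o(\psi_{n,k}(\beta)^2)$.*

The bound in (ii) is attained, for all $\beta$ at once, by a Laplace prior.

**Theorem 5.2.** *Let $k\in\{1,2\}$ and let $\xi_\ell$ be independent standard Laplace variables. Let $\Pi_n$ be the law of $(\gamma_\ell\xi_\ell)$, where $\gamma_\ell=0$ for $\ell>n^2$ and*
$$\gamma_\ell=n^{-1/2}\min\Big\{1,\Big(\frac{nr_n^2}{\ell\log n}\Big)^{1/(2k)}\Big\},\qquad \ell\le n^2 .$$
*Then for all $q\ge1$ and $\beta>0\vee(2/q-1)$, uniformly over each ball of $B^\beta_q$,*
$$R_k\lesssim r_n^2+\psi_{n,k}(\beta)^2 .$$

**Remark 5.3.** A prior which is minimax for smoothness $\alpha$ has $\rho=\alpha/(2\alpha+1)$ at the origin. For $\beta<\alpha$ the best exponent of its posterior is then
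$$\frac{\beta(1+\alpha)}{(1+\beta)(1+2\alpha)} .$$
This lies strictly between the exponent $\beta/(1+\alpha+\beta)$ of the $\alpha$-regular Laplace prior [3, 2] and the minimax exponent.

For $\rho=\frac12$, which corresponds to allowing arbitrarily high smoothness, the optimal rates of the posterior and of its mean are
$$\psi_{n,1}(\beta)=\Big(\frac{\log n}{n}\Big)^{\frac{\beta}{2\beta+2}},\qquad \psi_{n,2}(\beta)=\Big(\frac{\sqrt{\log n}}{n}\Big)^{\frac{\beta}{2\beta+3/2}} .$$
By contrast, the posterior *mode* under a Laplace prior is a soft thresholding estimator, which can attain $(\log n/n)^{\beta/(2\beta+1)}$ for all these $\beta$ [13]. Castillo, Schmidt-Hieber and van der Vaart [11] found a gap between the mode and the posterior for the LASSO. In adaptation to smoothness, the mode, the mean and the posterior have three different exponents, even after optimizing over all log-concave priors.

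### 5.2. Mixtures of log-concave priors

Let $\Pi^1,\dots,\Pi^J$ be log-concave priors, and put
$$Q(\cdot|X)=\sum_{j\le J}\omega_j(X)\,\Pi^j(\cdot|X)$$
for arbitrary data-dependent probability weights $\omega_j$. This includes hierarchical and empirical Bayes procedures.

**Theorem 5.4.** *Fix $q$, $K>0$ and a compact interval of admissible smoothness levels. There is $C$ such that the following holds for large $n$. Let $\beta_1<\dots<\beta_N$ lie in the interval, with gaps at least $C/\log n$, and suppose that*
$$\sup_{\theta_0\in\mathcal F^{\beta_i}_q}E_{\theta_0}Q\big(|\theta-\theta_0|>Kn^{-\beta_i/(2\beta_i+1)}\,\big|\,X\big)\le\eta,\qquad i=1,\dots,N .$$
*Then $J\ge(1-4\eta)N$.*

Thus adaptation to $N$ fixed smoothness levels needs $N$ components. Uniform adaptation over an interval needs a hyperparameter which takes at least a constant times $\log n$ values.

### 5.3. Estimates relating to the risks

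Let $I_D=\{D,\dots,2D-1\}$, and let $R_k^D$ be the contribution of the coordinates in $I_D$ to $R_k$. For $D\ge8$ and $a>0$, the Varshamov–Gilbert bound [25, Lemma 2.9] gives a set $\mathcal H(D,a)$ of at least $2^{D/8}$ sequences supported on $I_D$, with entries $\pm a/\sqrt D$, such that for distinct $h,h'\in\mathcal H(D,a)$
$$|h|=a,\qquad|h-h'|\ge a/\sqrt2,\qquad\|h\|_{B^\beta_q}\lesssim aD^\beta. \tag{6}$$
The last constant is uniform over compact sets of $\beta$.

**Lemma 5.5.** *Let the prior be log-concave, $D\ge64$ and $\epsilon^2\ge D/n$. If $R_2\le\epsilon^2$ on $\theta_0+\mathcal H(D,24\epsilon)$, then for a universal $c>0$*
$$R^D_k(\theta_0)\ge c\,\frac{D^{k+1}}{n^{k+1}\epsilon^{2k}},\qquad k=1,2 .$$

**Lemma 5.6.** *Let $y\sim N(\mu,1)$, with prior density proportional to $e^{-\lambda|\cdot|}$, where $\lambda\ge1$. The corresponding one-dimensional risks satisfy $R_k(\mu)\le C\{(\mu^2\wedge\lambda^2)+\lambda^{-2k}\}$ for $k=1,2$, with $C$ universal.*

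## References

[1] S. Agapiou and I. Castillo. Heavy-tailed Bayesian nonparametric adaptation. *Ann. Statist.* 52, 2024.

[2] S. Agapiou, I. Castillo and P. Egels. Leveraging tails for adaptation. arXiv:2606.20480, 2026.

[3] S. Agapiou, M. Dashti and T. Helin. Rates of contraction of posterior distributions based on $p$-exponential priors. *Bernoulli* 27, 2021. arXiv:1811.12244.

[4] S. Agapiou and A. Savva. Adaptive inference over Besov spaces in the white noise model using $p$-exponential priors. *Bernoulli* 30, 2024.

[5] S. Agapiou and S. Wang. Laplace priors and spatial inhomogeneity in Bayesian inverse problems. *Bernoulli* 30, 2024.

[6] C. Borell. Convex measures on locally convex spaces. *Ark. Mat.* 12, 1974.

[7] H. J. Brascamp and E. H. Lieb. On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems. *J. Funct. Anal.* 22, 1976.

[8] L. D. Brown and M. G. Low. A constrained risk inequality with applications to nonparametric functional estimation. *Ann. Statist.* 24, 1996.

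[9] I. Castillo. Lower bounds for posterior rates with Gaussian process priors. *Electron. J. Stat.* 2, 2008.

[10] I. Castillo and R. Nickl. On the Bernstein–von Mises phenomenon for nonparametric Bayes procedures. *Ann. Statist.* 42, 2014.

[11] I. Castillo, J. Schmidt-Hieber and A. van der Vaart. Bayesian linear regression with sparse priors. *Ann. Statist.* 43, 2015.

[12] D. D. Cox. An analysis of Bayesian inference for nonparametric regression. *Ann. Statist.* 21, 1993.

[13] D. L. Donoho and I. M. Johnstone. Ideal spatial adaptation by wavelet shrinkage. *Biometrika* 81, 1994.

[14] D. Freedman. On the Bernstein–von Mises theorem with infinite-dimensional parameters. *Ann. Statist.* 27, 1999.

[15] S. Ghosal, J. K. Ghosh and A. W. van der Vaart. Convergence rates of posterior distributions. *Ann. Statist.* 28, 2000.

[16] M. Giordano. Besov-Laplace priors in density estimation: optimal posterior contraction rates and adaptation. *Electron. J. Stat.* 17, 2023.

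[17] M. Hoffmann, J. Rousseau and J. Schmidt-Hieber. On adaptive posterior concentration rates. *Ann. Statist.* 43, 2015.

[18] B. T. Knapik, A. W. van der Vaart and J. H. van Zanten. Bayesian inverse problems with Gaussian priors. *Ann. Statist.* 39, 2011.

[19] J. Kuelbs and W. V. Li. Metric entropy and the small ball problem for Gaussian measures. *J. Funct. Anal.* 116, 1993.

[20] B. Maurey. Some deviation inequalities. *Geom. Funct. Anal.* 1, 1991.

[21] M. Neykov. On the minimax rate of the Gaussian sequence model under bounded convex constraints. arXiv:2201.07329, 2022.

[22] K. Ray. Adaptive Bernstein–von Mises theorems in Gaussian white noise. *Ann. Statist.* 45, 2017.

[23] J. Rousseau and B. Szabó. Asymptotic frequentist coverage properties of Bayesian credible sets for sieve priors. *Ann. Statist.* 48, 2020.

[24] B. Szabó, A. W. van der Vaart and J. H. van Zanten. Frequentist coverage of adaptive nonparametric Bayesian credible sets. *Ann. Statist.* 43, 2015.

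[25] A. B. Tsybakov. *Introduction to Nonparametric Estimation.* Springer, 2009.

[26] A. W. van der Vaart and J. H. van Zanten. Rates of contraction of posterior distributions based on Gaussian process priors. *Ann. Statist.* 36, 2008.

---

# Supplementary material

## A. Proofs of Section 2

*Proof of Proposition 2.2.* Let $B=B(v,t\epsilon)$. The set $tB(\theta_j,\epsilon)+(1-t)B$ is contained in
$$C_j=B\big(t\theta_j+(1-t)v,\ (2-t)t\epsilon\big).$$
The centres of the $C_j$ are at least $4t\epsilon$ apart, so these balls are disjoint. By log-concavity,
$$1\ge\sum_j\nu(C_j)\ge Me^{-tP}\nu(B)^{1-t}\ge Me^{-tP}\nu(B).\qquad\square$$

## B. Proofs of Section 3

*Proof of Proposition 3.1.* Write $\langle\cdot,\cdot\rangle_N$ and $|\cdot|_N$ for the inner product and norm of the first $N$ coordinates, and set
$$\mathcal L_N(x,\theta)=\exp\big(n\langle x,A\theta\rangle_N-\tfrac n2|A\theta|_N^2\big).$$
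Under $P_0^{(n)}$, these are the conditional expectations of the full likelihood ratio $\mathcal L(x,\theta)>0$ given the first $N$ coordinates. By martingale convergence in $L_1(\Pi)$, we have $\mathcal L_N(x,\cdot)\to\mathcal L(x,\cdot)$ in $L_1(\Pi)$ for almost every $x$. Each $\mathcal L_N(x,\cdot)$ is continuous and log-concave. Hence the posterior is a total variation limit of log-concave measures, and is log-concave.

Let $g=Ah$, and let $\Lambda_N(x)$ and $\Lambda(x)$ be the $\Pi$-integrals of $\mathcal L_N(x,\cdot)$ and $\mathcal L(x,\cdot)$. For almost every $x$ the above convergence holds at $x$, $x+g$ and $x+2g$. Then $\mathcal L(x+sg,\theta)=\mathcal L(x,\theta)e^{sn\langle g,A\theta\rangle}$ for $s=1,2$ and $\Pi$-almost every $\theta$. Consider
$$G(s)=e^{-ns^2|g|_N^2/2}\Lambda_N(x+sg)=\int\exp\big(n\langle x,A\theta\rangle_N-\tfrac n2|A\theta-sg|_N^2\big)\,\Pi(d\theta).$$
The exponent is jointly concave in $(s,\theta)$, so (2) gives $G(0)G(2)\le G(1)^2$. Letting $N\to\infty$,
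$$\Lambda(x)\Lambda(x+2g)\le e^{n|g|^2}\Lambda(x+g)^2 .$$
By the Cauchy–Schwarz inequality,
$$\Pi(B|x+g)^2\le\Pi(B|x)\,\frac{\Lambda(x)\Lambda(x+2g)}{\Lambda(x+g)^2}\le e^{n|g|^2}\,\Pi(B|x).\qquad\square$$

*Proof of Theorem 3.2.* Let $X\sim P^{(n)}_{\theta_0}$. Then $X^j=X+A(\theta_j-\theta_0)$ has law $P^{(n)}_{\theta_j}$. Call $j$ good if $\Pi(B(\theta_j,\epsilon)|X^j)\ge\frac12$. By Markov's inequality, each $j$ fails to be good with probability at most $2\eta$. A second application shows that at least $M/2$ indices are good, with probability at least $1-4\eta$.

For good $j$, Proposition 3.1 gives $\Pi(B(\theta_j,\epsilon)|X)\ge e^{-\Delta}/4$. Proposition 2.2, applied to $\Pi(\cdot|X)$ and the good indices, bounds the mass of every ball of radius $t\epsilon$ by $2\cdot4^te^{t\Delta}/M\le 8e^{t\Delta}/M$. $\square$

*Proof of Lemma 3.4.* With probability tending to one, uniformly over $\mathcal F_0$, we have $\hat r>c\epsilon_n$ and the ball of radius $K\epsilon_n$ around $\theta_0$ has mass exceeding $\delta\vee(1-\delta)$. This ball then meets the credible ball, so
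$$d(\hat\theta,\theta_0)\le\hat r+K\epsilon_n\le(1+K/c)\,\hat r .$$
On the same event, the infimum of $\hat r$ over all centres is at most $K\epsilon_n$. Finally, contraction at a rate $o(\epsilon_n)$ would give a ball of radius $c\epsilon_n$ with mass tending to one. $\square$

*Proof of Corollary 3.6.* Take $\kappa=4K\vee(16/(1-\delta))^2$. Apply Theorem 3.2 with $\epsilon=K\epsilon_n$, $\Delta=C_\kappa\log M$ and $t=1/(2C_\kappa)$. Uniform contraction allows $\eta\to0$, uniformly in $\theta_0$. On the resulting event, every ball of radius $tK\epsilon_n$ has mass at most $8M^{-1/2}<1-\delta$. $\square$

## C. Proofs of Section 4

*Proof of Theorem 4.1.* Constants may depend on $\kappa$.

i) Let $a=2\kappa\epsilon_n$ and $D=\lfloor ca^{-1/\beta}\rfloor$. By (6), for small $c$ the points of $\theta_0+\mathcal H(D,a)$ lie in $\mathcal F$ and are $\kappa\epsilon_n$-separated. Moreover, $n|Ah|^2\lesssim nD^{-2s}a^2\lesssim D\lesssim\log M$.

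ii) Take $\theta_j=\theta_0+\kappa\epsilon_n\phi_{D,j}$, with $M=D=\lfloor(a_0/(\kappa\epsilon_n))^{1/\beta}\rfloor$. Then $n\|\theta_j-\theta_0\|_{L_2}^2\lesssim n\epsilon_n^{2+1/\beta}=\log n\lesssim\log M$.

iii) Choose an integer $i$ with $2^i\ge8c_*\kappa$. For large $n$ there is $\epsilon\ge\frac12\epsilon_{n/T^i}\ge4c_*\kappa\epsilon_n$ such that $M=M_{\rm loc}(\epsilon)$ satisfies $n\epsilon^2\le T^i\log M$. In particular $M\to\infty$. Let $x_1,\dots,x_M\in\mathcal F\cap B(\theta,\epsilon)$ be a corresponding separated set, and put $\theta_j=\theta_0+(x_j-\theta)/4$. These points lie in $\mathcal F$ by symmetry and convexity. They are $\kappa\epsilon_n$-separated, and $n|\theta_j-\theta_0|^2\le T^i\log M$. $\square$

*Proof of Theorem 4.2.* Fix $w_0\in\mathcal F_0$; all bounds below are uniform in $w_0$. Write $\epsilon=\epsilon_n$ and $f_0=f_{w_0}$. Let $p_w$ be the density of one observation and $\mathcal L(w)=\prod_i(p_w/p_{w_0})(X_i)$. In both models $\log p_w$ is concave and continuous in $w$, so the posterior $\nu$ is log-concave. Also $|\log(p_w/p_{w_0})|\le2\|w-w_0\|_\infty$. Since $p_w/p_{w_0}$ has mean one, Hoeffding's lemma gives
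$$E_{w_0}\log(p_{w_0}/p_w)\le2\|w-w_0\|_\infty^2 . \tag{C.1}$$

*Step 1: posterior mass near alternatives.* Let $D=\lfloor(a_0/(2\epsilon))^{1/\beta}\rfloor$. For $\tau\in\{\pm1\}^D$ put
$$w_\tau=w_0+2\epsilon\sum_i\tau_i\phi_{D,i}\in\mathcal F,\qquad B_\tau=\{w:\|w-w_\tau\|_\infty\le\epsilon\}.$$
These balls are disjoint, so (4) implies $2^D\le e^{n\epsilon^2}$.

We argue as in [15, Lemma 8.1]. Let $\zeta_\tau$ be the average of $\log(p_w/p_{w_0})$ under $\Pi_n$ conditioned on $B_\tau$. Then $|\zeta_\tau|\le6\epsilon$, and $E_{w_0}\zeta_\tau\ge-18\epsilon^2$ by (C.1). Hoeffding's inequality shows that $\sum_i\zeta_\tau(X_i)<-30n\epsilon^2$ has probability at most $e^{-2n\epsilon^2}$. We take a union bound over $\tau$ and use Jensen's inequality, and we apply Markov's inequality to $\int\mathcal L\,d\Pi_n$. With probability at least $1-2e^{-n\epsilon^2}$, this gives for all $\tau$
$$\int_{B_\tau}\mathcal L\,d\Pi_n\ge e^{-31n\epsilon^2},\qquad\nu(B_\tau)\ge e^{-32n\epsilon^2}. \tag{C.2}$$
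We work on this event.

*Step 2: contraction.* In density estimation put $d_n(w,w')=d(f_w,f_{w'})$. In classification put $d_n(w,w')^2=n^{-1}\sum_i(f_w-f_{w'})^2(U_i)$. The density $p_{(w+w')/2}$ equals $\sqrt{p_wp_{w'}}$ divided by the Hellinger affinity, taken conditionally on $U$ in classification. The affinity is at most $e^{-d_n^2/2}$ in the first model and at most $e^{-(f_w-f_{w'})^2(U)/2}$ in the second. Hence
$$\mathcal L\big(\tfrac12(w+w')\big)\ge\sqrt{\mathcal L(w)\mathcal L(w')}\;e^{nd_n(w,w')^2/2}.$$

Let $S=\{w:d_n(w,w_0)>11\epsilon\}$ and fix $\tau$. On $B_\tau$ we have $d_n(w,w_0)\le5\epsilon$, by (C.1) in the first model and directly in the second. Thus $S$ and $B_\tau$ are at $d_n$-distance at least $6\epsilon$. Following Maurey's proof of Gaussian concentration [20], we apply (2) with $t=\frac12$ and
$$F=\mathcal L1_S,\qquad G=\mathcal L1_{B_\tau},\qquad H=e^{-18n\epsilon^2}\mathcal L .$$
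This gives $\nu(S)\nu(B_\tau)\le e^{-36n\epsilon^2}$, so $\nu(S)\le e^{-4n\epsilon^2}$. Contraction in density estimation follows.

In classification, let $S'=\{w\notin S:d(f_w,f_0)>18\epsilon\}$. The law of the $U_i$ does not depend on $w$, and $e^{-v}\le1-v/2$ on $[0,1]$. Fubini's theorem and a Chernoff bound therefore give
$$E_{w_0}\int_{S'}\mathcal L\,d\Pi_n\le e^{121n\epsilon^2-162n\epsilon^2}.$$
By (C.2), the expectation of $\nu(S')$ on our event is at most $e^{-10n\epsilon^2}$. This proves contraction in classification.

*Step 3: spread.* For $u\in[\frac18,\frac38]$ put $x_i=(i-1+u)/D$ and $x_i'=x_i+1/(2D)$. For $I\subset\{1,\dots,D\}$ define the seminorm
$$\|w\|_{u,I}=\tfrac12\max_{i\in I}|w(x_i)-w(x_i')|\le\|w\|_\infty .$$
If $\tau$ and $\tau'$ differ on $I$, then $\|w_\tau-w_{\tau'}\|_{u,I}=4\epsilon$. Let $t=D/(320n\epsilon^2)<1$. By (C.2) and Proposition 2.2,
$$\nu(C)\le e^{D/10}\,2^{-|I|}\quad\text{whenever }C\text{ has }\|\cdot\|_{u,I}\text{-diameter at most }t\epsilon. \tag{C.3}$$

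Let $\chi$ be the logarithm or the logit, according to the model, so that $\chi(f_w)-w$ is a constant function. Since $\mathcal F$ is bounded, there are constants $b,C_0>0$ such that $\chi$ is $C_0$-Lipschitz on the $2b$-neighbourhood of the range of $f_0$. For a measurable function $g$ define
$$S_g=\big\{w:\|f_w-f_0\|_{L_1}\le b/160,\ \ \|f_w-g\|_{L_1}\le t\epsilon/(320C_0)\big\}.$$
Call $x$ bad for $w$ if $|f_w-f_0|(x)>b$ or $|f_w-g|(x)>t\epsilon/(2C_0)$. Call an index $i$ bad if $x_i$ or $x_i'$ is bad.

For $w\in S_g$, the bad points have Lebesgue measure at most $1/80$. If $u$ is uniform on $[\frac18,\frac38]$, the expected number of bad indices is thus at most $D/20$. With probability at least $\frac12$ over $u$, there are therefore at most $D/10$ bad indices.

Fix $u$ and $I$, and take $n$ so large that $t\epsilon/(2C_0)\le b$. If no index of $I$ is bad for $w$, then for all $i\in I$
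$$\big|w(x_i)-w(x_i')-\chi(g(x_i))+\chi(g(x_i'))\big|\le t\epsilon .$$
The set of such $w$ has $\|\cdot\|_{u,I}$-diameter at most $t\epsilon$. There are at most $e^{0.33D}$ sets $I$ with $|I|\ge0.9D$. Fubini's theorem and (C.3) now give, for every $g$,
$$\nu(S_g)\le2\,e^{0.33D}\,e^{D/10}\,2^{-0.9D}\le2e^{-D/6}.$$
By Step 2, the first restriction in $S_g$ removes posterior mass $o_P(1)$. Since $t\epsilon\asymp n^{-1}\epsilon^{-1-1/\beta}$, this proves (5).

If $\epsilon\asymp n^{-\beta/(2\beta+1)}$, the radius in (5) is of order $\epsilon$. The last assertion follows because the $L_1$-distance is at most $2d$. $\square$

*Proof of Theorem 4.3.* We use the seminorm $\|w\|=\sup w-\inf w$. There is $b>0$ with $f_w\ge b$ for all $w\in\mathcal F$. For any $w,w'$ with $f_w,f_{w'}\ge b/2$,
$$\|w-w'\|\le(4/b)\,\|f_w-f_{w'}\|_\infty . \tag{C.4}$$
Hence, uniformly over $\mathcal F$, the posterior concentrates on the $\|\cdot\|$-ball of radius $\epsilon=4K\epsilon_n/b$ around the truth.

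Fix $w_0\in\mathcal F_0$. Put $D=\lfloor(a_0/(2\epsilon))^{1/\beta}\rfloor$ and $w_j=w_0+2\epsilon\phi_{D,j}$ for $1\le j\le D$. The points $w_0,\dots,w_D$ are at mutual distance $4\epsilon$. Let $B_j=B(w_j,\epsilon)$.

The total variation distance between $f_{w_j}$ and $f_{w_0}$ is at most $C\epsilon/D$. Couple a sample $X^j$ from $f_{w_j}$ optimally with the sample $X$ from $f_{w_0}$, observation by observation. Since $n\epsilon/D\to\infty$, the number $N_j$ of differing observations is at most $2Cn\epsilon/D$ with probability tending to one, uniformly in $j$.

Let $\nu$ and $\nu^j$ be the posteriors given $X$ and $X^j$. Then $d\nu^j/d\nu$ is proportional to $e^{V}$, where
$$V(w)=\sum_i\big\{(w-w_0)(X^j_i)-(w-w_0)(X_i)\big\}.$$
On $B_0\cup B_j$ we have $|V|\le5\epsilon N_j$. Therefore
$$\nu(B_j)\ge e^{-10\epsilon N_j}\,\nu^j(B_j)\,\nu(B_0).$$
Now $n\epsilon^2/D\lesssim\log n$. By Markov's inequality, with probability tending to one at least half of the indices $j$ satisfy $\nu(B_j)\ge n^{-C'}$. Proposition 2.2 then bounds the mass of every $\|\cdot\|$-ball of radius $t\epsilon$ by $2n^{C't}/D$. This tends to zero for a small fixed $t$.

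Finally, by (C.4), the set $\{w:f_w\ge b/2,\ \|f_w-g\|_\infty\le bt\epsilon/8\}$ has diameter at most $t\epsilon$, for every $g$. The restriction $f_w\ge b/2$ removes posterior mass $o_P(1)$. $\square$

## D. Proofs of Section 5

*Proof of Theorem 5.1.* Let $T_n=n^{k+1}r_n^2$ in case (i), and $T_n=n^{k+1}r_n^2/\log n$ in case (ii). Put $N_\beta=T_n^{1/(2k\beta+k+1)}$, so that the squared rate in question is $N_\beta^{-2\beta}$. The condition $\beta/(2\beta+1)<\rho$ implies $N_\beta^{2\beta+1}\le n^{1-c}$ for some $c>0$, locally uniformly in $\beta$.

Suppose that, along a subsequence,
$$\sup_{\mathcal F^\beta_q}R_k\le u_n^2N_\beta^{-2\beta},\qquad u_n\to0. \tag{D.1}$$
We may assume $u_n\ge1/\log n$. Let $D$ be the power of two with $D\le N_\beta<2D$, and let $\epsilon=u_nN_\beta^{-\beta}$. For large $n$ we have $\epsilon^2\ge D/n$, and $\theta_0+\mathcal H(D,24\epsilon)\subset\mathcal F^\beta_q$ by (6). Lemma 5.5 yields
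$$R_k^D(\theta_0)\gtrsim u_n^{-2k}\,T_n/n^{k+1}. \tag{D.2}$$
In case (i) the right hand side is $u_n^{-2k}r_n^2$, which contradicts $R_k(\theta_0)\lesssim r_n^2$.

In case (ii), suppose that such an interval exists. The maximal risk is monotone in $\beta$, hence measurable. By Egorov's theorem, (D.1) holds with a common $u_n$ on a set of $\beta$ of positive measure, contained in a compact subinterval. On that subinterval $|\partial_\beta\log N_\beta|\asymp\log n$, so these $\beta$ produce at least $c\log n$ different powers of two $D$. The blocks $I_D$ are disjoint. Summing (D.2) over them again gives $R_k(\theta_0)\gtrsim u_n^{-2k}r_n^2$, a contradiction. $\square$

*Proof of Theorem 5.2.* Put $T=n^{k+1}r_n^2/\log n$ and $\lambda_\ell=1/(\sqrt n\gamma_\ell)\ge1$ for $\ell\le n^2$. Then
$$n^{-1}\sum_{\ell\le n^2}\lambda_\ell^{-2k}\le\sum_{\ell\le n^2}\frac{r_n^2}{\ell\log n}\lesssim r_n^2 .$$
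At most $nr_n^2$ indices have $\lambda_\ell=1$, and the others satisfy $\lambda_\ell^2/n=(\ell/T)^{1/k}$. Lemma 5.6, applied to $\sqrt nX_\ell$, gives
$$R_k(\theta)\lesssim r_n^2+\sum_\ell\big\{\theta_\ell^2\wedge(\ell/T)^{1/k}\big\}+\sum_{\ell>n^2}\theta_\ell^2 . \tag{D.3}$$

Let $s=q\wedge2$. On a ball of $B^\beta_q$ we have $\sum_{I_D}|\theta_\ell|^s\lesssim D^{1-s/2-\beta s}$, by Hölder's inequality if $q>2$. The contribution of $I_D$ to the middle term of (D.3) is thus at most a constant times
$$\min\Big\{D\,(D/T)^{1/k},\ \ D^{1-s/2-\beta s}\,(D/T)^{(2-s)/(2k)}\Big\}.$$
The first expression is a positive power of $D$. The second is a negative power of $D$, because $\beta>2/s-1$. Both equal $\psi_{n,k}(\beta)^2$ at $D=T^{1/(2k\beta+k+1)}$. The sum over powers of two is therefore $O(\psi_{n,k}(\beta)^2)$.

Finally, $\beta+\frac12-\frac1s\ge\beta/2$, so the last term of (D.3) is $O(n^{-2\beta})$. Since $T\le n^{k+1}$, this is also $O(\psi_{n,k}(\beta)^2)$. $\square$

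*Proof of Theorem 5.4.* We may assume $J\le N\lesssim\log n$. Put $\epsilon_i=Kn^{-\beta_i/(2\beta_i+1)}$ and $D_i=\lfloor cn\epsilon_i^2\rfloor$. By (6), for a small fixed $c$ the set $\mathcal H_i=\mathcal H(D_i,6\epsilon_i)$ is a $4\epsilon_i$-separated subset of $\mathcal F^{\beta_i}_q$.

Write $X^\theta=\theta+n^{-1/2}Z$, with the same noise for all $\theta$. Call level $i$ good if $Q(B(\theta,\epsilon_i)|X^\theta)\ge\frac12$ for at least half of the $\theta\in\mathcal H_i$. As in the proof of Theorem 3.2, each level is good with probability at least $1-4\eta$. Fix a value of $Z$ for which at least $(1-4\eta)N$ levels are good, and for which the finitely many applications of Proposition 3.1 below are valid.

By the pigeonhole principle, each good level $i$ has a component $j(i)$ and a subset $\mathcal S_i\subset\mathcal H_i$ of size at least $2^{D_i/8}/(2J)$, such that
$$\Pi^{j(i)}\big(B(\theta,\epsilon_i)\,\big|\,X^\theta\big)\ge\tfrac12,\qquad\theta\in\mathcal S_i .$$
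Let $i<i'$ be good levels and $\theta'\in\mathcal S_{i'}$. Every $\theta\in\mathcal S_i$ satisfies $|\theta-\theta'|\le12\epsilon_i$. By Propositions 3.1 and 2.2,
$$\sup_v\Pi^{j(i)}\big(B(v,t\epsilon_i)\,\big|\,X^{\theta'}\big)\le8J\,e^{144tn\epsilon_i^2}\,2^{-D_i/8}<\tfrac12$$
for a small fixed $t$ and large $n$. If $C$ is large enough, then $\epsilon_{i'}\le t\epsilon_i$. Since $\Pi^{j(i')}(B(\theta',\epsilon_{i'})|X^{\theta'})\ge\frac12$, we conclude that $j(i)\ne j(i')$. Distinct good levels thus use distinct components. $\square$

*Proof of Lemma 5.5.* Let $v_\ell(X)$ be the posterior variance of $\theta_\ell$. By Proposition 3.1, the posterior given all coordinates other than $X_\ell$ is log-concave. The law of $\theta_\ell$ given $X$ is therefore proportional to $e^{-n(X_\ell-\theta_\ell)^2/2}$ times a log-concave measure which does not depend on $X_\ell$. Hence $\partial m_\ell/\partial X_\ell=nv_\ell$, and $v_\ell\le1/n$ by [7].

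Let $\|\cdot\|$ be the Euclidean norm of the coordinates in $I_D$. On $\theta_0+\mathcal H(D,24\epsilon)$ we have $R^D_1\le\epsilon^2+D/n\le2\epsilon^2$. By Markov's inequality and (6), Theorem 3.2 applies with $4\epsilon$ in place of $\epsilon$, with $\eta=\frac18$ and with $\Delta=576n\epsilon^2$. Take $t=D\log2/(16\Delta)<1$. With probability at least $\frac12$, every ball of radius $4t\epsilon$ has posterior mass at most $8\cdot2^{-D/16}\le\frac12$. Using the ball centred at the posterior mean, we obtain
$$R_1^D(\theta_0)\ge\sum_{\ell\in I_D}E_{\theta_0}v_\ell\ge4t^2\epsilon^2\ge c\,\frac{D^2}{n^2\epsilon^2}.$$

Gaussian integration by parts gives $E_{\theta_0}(Z_\ell m_\ell)=\sqrt n\,E_{\theta_0}v_\ell$, so ${\rm Var}_{\theta_0}m_\ell\ge n(E_{\theta_0}v_\ell)^2$. By the Cauchy–Schwarz inequality,
$$R^D_2(\theta_0)\ge\frac nD\Big(\sum_{\ell\in I_D}E_{\theta_0}v_\ell\Big)^2\ge c^2\frac{D^3}{n^3\epsilon^4}.\qquad\square$$

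*Proof of Lemma 5.6.* The posterior density is proportional to $e^{yz-z^2/2-\lambda|z|}$. Its mean $m(y)$ and variance $v(y)$ satisfy $m(0)=0$ and $m'=v\le1$, so $|m(y)|\le|y|$. Integration by parts gives $|m(y)-y|\le\lambda$. Hence both risks are $O(\lambda^2)$, which settles the case $|\mu|>\lambda/4$.

For $|y|\le\lambda/2$, restrict the normalizing integral to $|z|\le1/\lambda$. This gives
$$v(y)\le\frac{\int z^2e^{-\lambda|z|/2}\,dz}{2e^{-2}/\lambda}\lesssim\lambda^{-2},\qquad\text{and hence}\qquad|m(y)|\lesssim\lambda^{-2}|y| .$$
Now let $|\mu|\le\lambda/4$. The event $|y|>\lambda/2$ implies $|y-\mu|>\lambda/4$, so $E[(1+y^2)1_{|y|>\lambda/2}]\lesssim\lambda^{-4}$. It follows that $Ev(y)\lesssim\lambda^{-2}$ and $Em(y)^2\lesssim\lambda^{-4}(1+\mu^2)$. Therefore $R_2(\mu)\lesssim\mu^2+\lambda^{-4}$, and $R_1(\mu)=R_2(\mu)+Ev(y)\lesssim\mu^2+\lambda^{-2}$. $\square$
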